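\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{thmalph}{Theorem}
\renewcommand{\thethmalph}{\Alph{thmalph}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{definition*}{Definition}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calJ}{\mathcal{J}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\tH}{\widetilde{H}}
\newcommand{\ntm}{\mathrm{ntm}}
\newcommand{\sing}{\mathrm{sing}}
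\newcommand{\fin}{\mathrm{f}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\upO}{O}
\DeclareMathOperator{\Mp}{Mp}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\GSpin}{GSpin}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Singular automorphic forms on $E_7$]{Singular automorphic forms on $E_7$: Next-to-minimal representations and theta series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Singular automorphic forms on classical groups are theta series, by theorems of Freitag, Howe and Li. We prove the analogous theorem for the groups of type $E_7$ attached to Albert algebras over a number field. The singular part of the automorphic $L^2$-space is generated by restrictions of theta functions over quadratic \'etale algebras. It consists of the trivial, minimal and next-to-minimal representations and of lifts of the automorphic spectrum of the metaplectic group $\Mp_2$. As consequences we find all singular modular forms on the exceptional tube domain, of every weight and level, and the automorphic multiplicity of the next-to-minimal representation of $E_{7(-25)}$ studied by Frahm, Weiske and Zhang.
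\end{abstract}

\maketitle

\section*{Introduction}

A representation of a simple Lie group is \emph{next-to-minimal} if it is attached to a nilpotent orbit lying directly above the minimal one. Frahm, Weiske and Zhang \cite{FWZ23} showed that most Hermitian groups have such a representation $\pi_\ntm$ at the end of a complementary series, and they give the role of next-to-minimal representations in the theory of automorphic forms as a reason to study them. For $E_{7(-25)}$, an automorphic form generating $\pi_\ntm$ has only degenerate Fourier coefficients along the Siegel parabolic subgroup. Asking where $\pi_\ntm$ occurs in the automorphic spectrum is therefore part of an older problem, that of finding all \emph{singular automorphic forms}.

For classical groups the answer is known. Freitag \cite{Fre91} proved that singular Siegel modular forms are linear combinations of theta series. Howe \cite{How81} and Li \cite{Li97} extended this to square integrable automorphic forms, using dual pairs in the stable range.

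The group $E_7$ belongs to no such dual pair. Resnikoff \cite{Res75} determined the singular scalar weights on the exceptional tube domain, and Kim \cite{Kim93} constructed forms of level one in these weights, $4$ and $8$. Minimal and next-to-minimal automorphic representations of $E_7$ were obtained from Eisenstein series in \cite{GRS97,GMV15,HS20}. Kobayashi and Savin \cite{KS15} proved multiplicity one for automorphic representations all of whose local components are realized on scalar-valued functions on a singular orbit. Over $\RR$, Dvorsky and Sahi \cite{DS98} matched the constituents of a tensor product of two minimal representations with representations of a form of $\Spin(9)$. These works do not determine which other singular automorphic forms exist. In this paper we determine all square integrable ones, over every number field, and all holomorphic ones over $\QQ$.

\subsection*{The singular spectrum}

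Let $F$ be a number field with adele ring $\A$, let $C$ be an octonion algebra over $F$, and let $J=H_3(C)$. The simply connected Koecher--Tits group $G$ of $J$ is of type $E_7$ and has a parabolic subgroup $Q=LU$ with $U\simeq J$. It is $E_{7(-25)}$ at the $d\geq0$ real places where $C$ is a division algebra, and split at all other places. A function $\phi$ on $[G]=G(F)\backslash G(\A)$ has Fourier coefficients $\phi_T$ along $U$, indexed by $T\in J$.

\begin{definition*}
The function $\phi$ has \emph{rank at most $r$} if $\phi_T=0$ whenever $T$ has rank $>r$. It is \emph{singular} if it has rank at most two. A \emph{theta function} is a smooth vector of rank at most one in $L^2([G])$.
\end{definition*}

Theta functions are the sums of constants and of vectors in the minimal automorphic representations (Proposition~\ref{prop:rank1}). The definition also applies to the group $G_E$ over a quadratic \'etale $F$-algebra $E$; for $E=F\times F$ we impose the rank condition in each variable. Let $L^2_\sing$ be the space of singular functions in $L^2([G])$.

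\begin{thmalph}[see Theorem~\ref{thm:span}]\label{thm:A}
For every quadratic \'etale algebra $E$, the restriction to $G(\A)$ of a theta function on $G_E$ is square integrable and singular. As $E$ varies, these restrictions span a dense subspace of $L^2_\sing$.
\end{thmalph}

For $r=1,2$ the group $L(F)$ has $(r+1)^d$ orbits on the elements of rank $r$. Let $\calT_r$ be a set of representatives. The stabilizer of $T\in\calT_2$ has a quotient $H_T=\Spin(V_T)$ with $\dim V_T=9$. A unitary representation $\sigma$ of $H_T(\A)$ thus gives by Mackey induction a representation $\Ind_T(\sigma)$ of $Q(\A)$; for $T\in\calT_1$ we only use $\Ind_T(1)$. Write the genuine automorphic $L^2$-space of $\Mp_2$ as $\int^\oplus\tau\,d\mu(\tau)$, and let $\theta_T(\tau)$ be the theta lift of $\tau$ to $H_T(\A)$, defined by the Hermitian form \eqref{eq:form}.

\begin{thmalph}[see Section~\ref{sec:decomposition}]\label{thm:B}
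There is a decomposition
\[
L^2_\sing\simeq\CC\ \oplus\ \bigoplus_{T\in\calT_1}\Pi_T\ \oplus\ \bigoplus_{T\in\calT_2}\Big(\Pi_T\oplus\int^\oplus\Pi_T(\tau)\,d\mu(\tau)\Big),
\]
where $\Pi_T$ and $\Pi_T(\tau)$ are the unique unitary extensions to $G(\A)$ of $\Ind_T(1)$ and $\Ind_T(\theta_T(\tau))$. The $\Pi_T$ are irreducible. The $\Pi_T(\tau)$ are irreducible or zero, and they are nonzero exactly when the local lifts at the $d$ non-split places are nonzero. The discrete spectrum is obtained by restricting $\tau$ to the discrete spectrum of $\Mp_2$. It is multiplicity free if $d\leq1$, in particular if $G$ is split or $F=\QQ$.
\end{thmalph}

The $\Pi_T$ are the small representations considered in \cite{KS15}, minimal for $T\in\calT_1$ and next-to-minimal for $T\in\calT_2$.

\subsection*{The Hermitian group $E_{7(-25)}$}

Now take $F=\QQ$ and $C$ definite, so that $G(\RR)=E_{7(-25)}$. Let $e_1,e_2,e_3$ be the diagonal idempotents of $J$.

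\begin{thmalph}[see Section~\ref{sec:ntm}]\label{thm:C}
The $\pi_\ntm$-isotypic subspace of $L^2([G])$ is the irreducible representation $\Pi_{e_1-e_2}=\pi_\ntm\otimes\Pi_\fin$. Hence, for $\Gamma=G(\QQ)\cap K_\fin$ with $K_\fin$ compact open, $\pi_\ntm$ has multiplicity $\dim\Pi_\fin^{K_\fin}$ in $L^2(\Gamma\backslash G(\RR))$.
\end{thmalph}

Let $\pi_{\min}$ be the holomorphic representation of $G(\RR)$ of scalar weight $4$. Its tensor square is a sum $\bigoplus_{k\geq0}\pi_k$ of holomorphic representations, indexed by the spaces $\calH^k(\RR^9)$ of spherical harmonics \cite{DS98}. Let $\varrho_k$ be the weight of $\pi_k$; thus $\varrho_0$ is the scalar weight $8$. The inclusion $\pi_k\subseteq\pi_{\min}\otimes\pi_{\min}$ defines a Rankin--Cohen bracket $\vartheta\mapsto[\vartheta]_k$, which differentiates a holomorphic theta function of weight $(4,4)$ and restricts the result to the diagonal.

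\begin{thmalph}[see Section~\ref{sec:holomorphic}]\label{thm:D}
Let $f$ be a nonconstant singular holomorphic modular form on the exceptional tube domain, for any congruence subgroup and any irreducible weight. Then $f$ is a theta function of weight $4$, or $f$ has weight $\varrho_k$ for some $k$ and is a finite sum of brackets $[\vartheta]_k$ of theta functions over $\QQ\times\QQ$ and over real quadratic fields. As a module over $G(\A_\fin)$, the space of all singular forms of weight $\varrho_k$ is
\[
\bigoplus_\tau\Pi_{e_1+e_2}(\tau)_\fin ,
\]
with one more summand $\Pi_\fin$ if $k=0$. Here $\tau$ runs over the representations of $\Mp_2(\A)$ generated by holomorphic cusp forms of weight $k+\frac92$, and every summand is nonzero and irreducible.
\end{thmalph}

The proof has three parts. We first use equidistribution of horospheres to express the Petersson norm of a singular form through its Fourier coefficients of top rank. This identifies the rank two spectrum with subspaces $\Sigma_T\subseteq L^2([H_T])$. We then show that $\Sigma_T$ lies in the closed span of the classical theta series of $V_T$. For cusp forms, conclusions of this kind are drawn from a pole of the standard $L$-function \cite{Moe97,GJS09}. Here the spectrum is not cuspidal, and the Satake parameters are at first known only up to a sign at each place. We determine the signs by restricting to $\Spin(4)$ and applying Ramakrishnan's multiplicity one theorem for $\SL_2$. Finally, the Fourier coefficients of restricted theta functions give all theta series of $V_T$.

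\subsection*{Structure of this article}
Section~\ref{sec:prelim} sets up the group and the notion of rank. The Petersson formula is proved in Section~\ref{sec:Petersson}. Section~\ref{sec:Spin9} treats automorphic forms on $\Spin(9)$, and Section~\ref{sec:spectrum} deduces Theorems~\ref{thm:A}--\ref{thm:D}.

\subsection*{Notation}
We fix a nontrivial character $\psi$ of $F\backslash\A$, with $\psi_\infty(x)=e^{2\pi ix}$ if $F=\QQ$, and a finite place $w$ of $F$. Automorphic quotients $[\,\cdot\,]$ of finite volume have volume one, and $R$ denotes right translation. Smooth functions and smooth vectors are required to be fixed by a compact open subgroup of the finite adelic group. Sums of unitary representations are Hilbert sums.

\section{Preliminaries}\label{sec:prelim}

We recall the structure of $G$ from \cite[Sections 2--4]{KS15} and adapt Howe's theory of rank \cite{How81,How82} to it.

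\subsection{The Siegel parabolic subgroup}

The idempotents $e_i$ give three commuting subgroups $\SL_2^{(i)}\subseteq G$ with coroots $h_i$. The torus generated by the $h_i$ has the roots $\pm2\epsilon_i$ and $\pm\epsilon_i\pm\epsilon_j$, with root groups $U_\alpha$ of dimension $1$ and $8$, and $U=\prod_{i\leq j}U_{\epsilon_i+\epsilon_j}$. There is a character $\lambda$ of $L$ with $\lambda(h_i(t))=t$. Its kernel $L'$ is simply connected of type $E_6$.

Put $\psi_T(u)=\psi(\tr(T\circ u))$, and let $L$ act on $J$ from the right by $\psi_{Tl}(u)=\psi_T(lul^{-1})$. The Fourier coefficients
\[
\phi_T(g)=\int_{[U]}\phi(ug)\overline{\psi_T(u)}\,du
\]
satisfy $\phi_{T\gamma}(g)=\phi_T(\gamma g)$ for $\gamma\in L(F)$. For a Schwartz function $\eta$ on $U$ we put $\hat\eta(T)=\int\eta(u)\psi_T(u)\,du$.

Let $\Omega_r\subseteq J$ be the variety of elements of rank $r$. For $r=1,2$ the groups $L(F)$ and $L'(F)$ have the same orbits on $\Omega_r(F)$. These are classified by the signatures at the $d$ non-split places, so distinct orbits remain distinct under $L(\A)$. We choose the representatives $T\in\calT_r$ of the form $\sum_{i\leq r}a_ie_i$. For fixed $r$ let
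\begin{gather*}
U^0=\prod_{i\leq j\leq r}U_{\epsilon_i+\epsilon_j},\qquad X=\prod_{i\leq r<j}U_{\epsilon_i+\epsilon_j},\\
Y=\prod_{i\leq r<j}U_{\epsilon_i-\epsilon_j},\qquad \bar Y=\prod_{i\leq r<j}U_{\epsilon_j-\epsilon_i}.
\end{gather*}
The stabilizer of $T$ in $L$ is $S_T=(H_T\ltimes\bar Y)\rtimes h_3(\Gm)$, and $s\in S_T$ acts on $\bar Y$ with modulus $|\lambda(s)|^{8r}$. For $r=1$, $H_T$ is the form of $\Spin(10)$ generated by $U_{\pm(\epsilon_2-\epsilon_3)}$. For $r=2$ it commutes with $h_3$ and equals $\Spin(V_T)$. Here $V_T$ is the orthogonal complement of $T$ in the upper left block $(H_2(C),{\det}_2)$, with the quadratic form
\[
\mathsf q=-{\det}_2/{\det}_2(T)\simeq\langle1\rangle\perp a_1a_2\,n_C ,
\]
and $n_C$ is the norm of $C$. Thus $V_T$ has Witt index $4$ wherever $C$ splits, and signature $(9,0)$ or $(1,8)$ at the other places.

Let $\sigma$ be a unitary representation of $H_T(\A)$, assumed trivial if $r=1$, and extend it trivially to $S_T(\A)$. We put
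\[
\Ind_T(\sigma)=\Ind_{S_T(\A)U(\A)}^{Q(\A)}(\sigma\otimes\psi_T)
\]
(unitary induction), and use the same notation locally.

\subsection{Jacobi groups}

Let $N=U^0XY$ and $\calJ=\SL_2^{(3)}\ltimes N$. The subgroup $U^0$ is central in $\calJ$. For invertible $T^0\in H_r(C)$, the quotient of $N$ by the kernel of $\psi_{T^0}|_{U^0}$ is a Heisenberg group. Its Schr\"odinger representation on functions on $Y$ extends to a representation $\omega_{T^0}$ of $\calJ$, on which $\SL_2^{(3)}$ acts through the Weil representation of a quadratic space of dimension $8r$ and trivial discriminant. The group $Y$ acts by translations. The functional $\varphi\mapsto\varphi(0)$ transforms under $U^0XU_{2\epsilon_3}$ by $\psi_{T^0}$ and under $h_3(t)$ by $|t|^{4r}$.

The elements of rank $r$ with upper left block $T^0$ are the $T^0y$ with $y\in Y$. Such an element is determined by its first $r$ rows, whose entries outside $T^0$ are arbitrary.

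\subsection{Rank}

\begin{lemma}\label{lem:local}
Let $k$ be a completion of $F$, let $\pi$ be a unitary representation of $G(k)$, and let $\pi^{(r)}$ be the spectral subspace of $U(k)$ belonging to $\Omega_r(k)$. Then $\pi^{(r)}$ is $G(k)$-invariant. For $r\leq2$, every bounded operator on $\pi^{(r)}$ that commutes with $Q(k)$ commutes with $G(k)$.
\end{lemma}

\begin{proof}
By the Howe--Moore theorem $\pi^{(0)}$ is the space of $G(k)$-fixed vectors. Let $r\in\{1,2\}$. By induction we may assume that $\pi^{(s)}=0$ for $s<r$. The spectral measure class is $L(k)$-invariant, and $\Omega_s(k)$ is a finite union of open orbits, so proper subvarieties of $\Omega_s$ are null sets. In particular the upper left $r\times r$ block $T^0$ of $T$ is invertible almost everywhere. The Stone--von Neumann theorem gives
\[
\pi|_{\calJ(k)}\simeq\int^\oplus\omega_{T^0}\otimes\kappa_{T^0}
\]
with unitary representations $\kappa_{T^0}$ of $\SL_2(k)$.

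Let $c(T)$ be the difference between the $(3,3)$-entry of $T$ and that of the element of rank $r$ with the same first $r$ rows. The spectrum of $\omega_{T^0}$ lies in $\{c=0\}$, so $c$ is the spectral parameter of $U_{2\epsilon_3}$ on $\kappa_{T^0}$. Now $c$ vanishes on $\Omega_r$, but not identically on $\Omega_s$ for $s>r$. Hence $\pi^{(r)}$ is obtained by replacing each $\kappa_{T^0}$ with its $U_{2\epsilon_3}$-fixed vectors, and these are fixed by $\SL_2(k)$. So $\pi^{(r)}$ is stable under $\SL_2^{(3)}(k)$, and an operator on it that commutes with $N(k)$ commutes with $\SL_2^{(3)}(k)$. Since $N\subseteq Q$, and since $Q(k)$ and $\SL_2^{(3)}(k)$ generate $G(k)$, the lemma follows.
\end{proof}

Applied to a direct sum, the lemma shows that a representation with $\pi=\pi^{(r)}$, $r\leq2$, is determined by its restriction to $Q(k)$.

\begin{lemma}\label{lem:global}
Let $v$ be any place, and let $L^2_r\subseteq L^2([G])$ be the spectral subspace of $U(F_v)$ belonging to $\Omega_r(F_v)$. Then $L^2_{\leq r}=\bigoplus_{s\leq r}L^2_s$ is the space of functions of rank at most $r$. In particular $L^2_r$ does not depend on $v$.
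\end{lemma}

\begin{proof}
Both spaces are closed and $G(\A)$-invariant, so it suffices to consider smooth vectors $\phi$. Let $\eta\in\calS(U(F_v))$ be such that $\hat\eta$ has compact support in the set of elements of rank $>r$. For $g$ with $g_v=1$ we have $(R(\eta)\phi)_T(g)=\hat\eta(T)\phi_T(g)$. If $\phi$ has rank at most $r$, then $R(\eta)\phi$ vanishes at all such $g$. They are dense in $[G]$ by weak approximation, so $\phi\in L^2_{\leq r}$. Conversely, if $\phi\in L^2_{\leq r}$, then $\hat\eta(T)\phi_T(g)=(R(\eta)R(g)\phi)_T(1)=0$ for all $g$ and $\eta$.
\end{proof}

\subsection{The minimal representation}

We write weights of split $E_7$ in terms of the simple roots, in Bourbaki's numbering. Then $2\rho=(34,49,66,96,75,52,27)$.

\begin{fact}[{\cite[Theorem 6.4]{HS20}, \cite{Sav94,GS05,Wem03}}]\label{fact:min}
The group $G(\A)$ has an irreducible automorphic representation, a residue of the Siegel Eisenstein series, whose component at each finite place is the minimal representation. This component has $U$-rank one, and its Iwahori-fixed vectors form the $8$-dimensional reflection representation. Its unnormalized exponents along a Borel subgroup are the sums of $(4,6,8,12,9,6,3)$ and one of
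\[
0,\quad\alpha_2,\quad\alpha_3,\quad\alpha_3+2\alpha_1,\quad\alpha_5,\quad\alpha_5+2\alpha_6,\quad\alpha_5+2\alpha_6+3\alpha_7 .
\]
\end{fact}

Of the exponents we only need that, coefficientwise, they are at most
\begin{equation}\label{eq:exponents}
(6,7,9,12,10,8,6)\leq\tfrac29\cdot2\rho .
\end{equation}

\section{A Petersson formula for singular forms}\label{sec:Petersson}

In this section $r\in\{1,2\}$. We show that the Fourier coefficients of rank $r$ give an isometric model of $L^2_r$.

\subsection{Invariance of Fourier coefficients}

The following argument uses Fourier--Jacobi coefficients as in \cite{Ike94}.

\begin{proposition}\label{prop:invariance}
Let $\phi$ be a smooth function on $[G]$ of rank at most $r$, and let $T\in\calT_r$. Then $\phi_T(sg)=|\lambda(s)|^{4r}\phi_T(g)$ for $s\in\bar Y(\A)h_3(\A^\times)$. If $r=1$, this holds for all $s\in S_T(\A)$.
\end{proposition}

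\begin{proof}
Fix $g\in G(\A)$ and $\varphi\in C_c^\infty(Y(\A))$. For $j\in\calJ(\A)$ put
\[
\vartheta(j)=\sum_{y\in Y(F)}(\omega_T(yj)\varphi)(0),\qquad\Psi(j)=\phi_T(jg)\overline{(\omega_T(j)\varphi)(0)}.
\]
The only element of rank at most $r$ with the same first $r$ rows as $T$ is $T$ itself. So the $\psi_T$-coefficient of $\phi$ along $U^0X$ is $\phi_T$, and unfolding gives
\[
f(m):=\int_{[N]}\phi(nmg)\overline{\vartheta(nm)}\,dn=\int_{Y(\A)}\Psi(ym)\,dy\qquad(m\in\SL_2^{(3)}(\A)).
\]
The first expression is left invariant under $\SL_2(F)$. The second is left invariant under $U_{2\epsilon_3}(\A)$, because $\Psi$ is left invariant under $(U^0XU_{2\epsilon_3})(\A)$ and $Y$ normalizes this group. Hence $f$ is constant. Since $h_3(t)$ acts on $Y$ with modulus $|t|^{-8r}$,
\[
f(h_3(t))=|t|^{-4r}\int_{Y(\A)}\phi_T(h_3(t)yg)\overline{\varphi(y)}\,dy .
\]
As $\varphi$ is arbitrary, $\phi_T(h_3(t)g)=|t|^{4r}\phi_T(g)$.

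The $s\in S_T(\A)$ for which the asserted identity holds for all $g$ form a closed subgroup. It contains $S_T(F)$ and $h_3(\A^\times)$. Since the ideles generate $\A$ additively, it contains $U_\alpha(\A)$ whenever $U_\alpha\subseteq S_T$ and $\langle\alpha,h_3\rangle=\pm1$. For $r=2$ these groups make up $\bar Y(\A)$. For $r=1$ they generate a dense subgroup of $H_T(\A)\bar Y(\A)$.
\end{proof}

\subsection{Equidistribution}

We need a version of Margulis' thickening argument (see \cite{EM93}) for unbounded functions.

\begin{lemma}\label{lem:equi}
Let $\mathbf G$ be a simply connected absolutely almost simple $F$-group, $a$ a nontrivial $F$-cocharacter, and $\mathbf N$ the unipotent subgroup on which $a$ has positive weights. Let $\nu$ be a compactly supported probability measure on $[\mathbf G]$ that is invariant under $\mathbf N(F_w)$. Then for every smooth vector $f$ of $L^1([\mathbf G])$,
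\[
\int f(xa(t))\,d\nu(x)\longrightarrow\int_{[\mathbf G]}f\qquad\text{as $t\to0$ in $F_w$.}
\]
\end{lemma}

\begin{proof}
By the Dixmier--Malliavin theorem we may assume that $f=R(\alpha)f'$, where $\alpha$ is continuous and compactly supported on the adelic group away from $w$, and $f'\in L^1$ is fixed by a compact open subgroup $K_w$. We may assume that $K_w=K^+K^-$ with $K^+\subseteq\mathbf N(F_w)$ and $a(t)^{-1}K^-a(t)\subseteq K_w$ for $|t|\leq1$. Then
\[
\int f(xa(t))\,d\nu(x)=\iint_{K_w}f(xka(t))\,dk\,d\nu(x)=\int_{[\mathbf G]}f'(xa(t))m(x)\,dx,
\]
where $m$ is the density of $\nu*(\alpha\otimes dk)$, a bounded function. By strong approximation and the Howe--Moore theorem, $\mathbf G(F_w)$ is mixing on $[\mathbf G]$. So the last integral tends to $\int f'\int m=\int f$.
\end{proof}

\subsection{The formula}

\begin{theorem}\label{thm:Petersson}
Let $\phi$ be a smooth vector in $L^2_{\leq r}$, and let $P_r\phi$ be its projection to $L^2_r$. Then
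\[
\|P_r\phi\|^2=\sum_{T\in\calT_r}\int_{H_T(F)\bar Y(\A)\backslash L'(\A)}|\phi_T(l)|^2\,dl .
\]
\end{theorem}

\begin{proof}
For $\eta\in C_c^\infty(U(F_w))$ and $l\in L(\A)$ we have $(R(\eta)\phi)_T(l)=\hat\eta(Tl_w)\phi_T(l)$. Let $\hat\eta$ increase to the indicator function of the set of elements of rank $\geq r$. Then $R(\eta)\phi\to P_r\phi$, so by monotone convergence it suffices to treat $R(\eta)\phi$. Thus we may assume that $\phi\in L^2_r$ and that only Fourier coefficients of rank $r$ are nonzero on $L(\A)$.

Choose $\beta\in C_c^\infty([L'])$ with $\beta\geq0$ and $\int\beta=1$. The cocharacter $z(t)=h_1(t^2)h_2(t^2)h_3(t^2)$ is central in $L$, and $|\phi|^2$ is a smooth vector of $L^1([G])$. By Lemma~\ref{lem:equi},
\[
I(t)=\int_{[L']}\int_{[U]}\beta(l)|\phi(ulz(t))|^2\,du\,dl\longrightarrow\|\phi\|^2\qquad(t\to0\text{ in }F_w).
\]
Put $\beta_0(l)=\int_{[\bar Y]}\beta(nl)\,dn$. By Parseval's identity, unfolding and Proposition~\ref{prop:invariance},
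\[
I(t)=\sum_{T\in\calT_r}\int_{H_T(F)\bar Y(\A)\backslash L'(\A)}\beta_0(l)\,|\phi_T(z(t)l)|^2\,dl .
\]
Let $b(t)=h_1(t^{-2})h_2(t)h_3(t)$ if $r=1$, and $b(t)=h_1(t^{-2})h_2(t^{-2})h_3(t^4)$ if $r=2$. This cocharacter of $L'$ centralizes $H_T$, its positive weights in $L'$ are those on $\bar Y$, and $z(t)b(t)\in S_T$. Substitute $b(t)l$ for $l$. The measure is multiplied by $|t|^{-48r}$, the inverse of the modulus of $b(t)$ on $\bar Y$. By Proposition~\ref{prop:invariance} we have $|\phi_T(z(t)b(t)l)|^2=|t|^{48r}|\phi_T(l)|^2$. Therefore
\[
I(t)=\sum_{T\in\calT_r}\int_{H_T(F)\bar Y(\A)\backslash L'(\A)}\beta_0(b(t)l)\,|\phi_T(l)|^2\,dl .
\]
Lemma~\ref{lem:equi} for $L'$ shows that $\beta_0(b(t)l)\to1$ for every $l$, and $0\leq\beta_0\leq\sup\beta$. By Fatou's lemma the right-hand side of the asserted formula is finite. The formula now follows by dominated convergence.
\end{proof}

\begin{corollary}\label{cor:model}
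There are $G(\A)$-invariant subspaces $L^2_T$ and closed $H_T(\A)$-invariant subspaces $\Sigma_T\subseteq L^2([H_T])$ such that
\[
L^2_r=\bigoplus_{T\in\calT_r}L^2_T,\qquad L^2_T|_{Q(\A)}\simeq\Ind_T(\Sigma_T).
\]
If $r=1$, then $\Sigma_T\subseteq\CC$. The commutant of $G(\A)$ on $L^2_T$ equals that of $H_T(\A)$ on $\Sigma_T$. Under the resulting bijection of closed invariant subspaces, $\calV\subseteq L^2_T$ corresponds to the closure of $\{\phi_T|_{H_T(\A)}:\phi\in\calV\text{ smooth}\}$.
\end{corollary}

\begin{proof}
By Proposition~\ref{prop:invariance} and Theorem~\ref{thm:Petersson}, the map $\phi\mapsto(\phi_T|_{Q(\A)})_T$ extends to a $Q(\A)$-equivariant isometry from $L^2_r$ into $\bigoplus_T\Ind_T(L^2([H_T]))$, with $\CC$ in place of $L^2([H_T])$ if $r=1$. The orbits $TL(\A)$ are disjoint. Mackey's imprimitivity theorem therefore gives the form of the image and its commutant under $Q(\A)$, and Lemma~\ref{lem:local} lets us replace $Q(\A)$ by $G(\A)$. For the last assertion, note that a smooth vector of $\Ind_T(\Sigma)$ is a continuous $\Sigma$-valued function on $Q(\A)$.
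\end{proof}

\section{Automorphic forms of rank two on $\Spin(9)$}\label{sec:Spin9}

We fix $T\in\calT_2$ and write $V=V_T$ and $H=H_T$. In this section we show that $\Sigma_T$ lies in the closed span of the theta series of $V$, and we decompose this span.

\subsection{A local condition}

Let $v$ be a finite place. The stabilizer in $H(F_v)$ of a $4$-dimensional isotropic subspace has a unipotent radical with centre $Z\simeq\Lambda^2F_v^4$. The characters of $Z$ are alternating forms. As in \cite{Li89b}, a unitary representation of $H(F_v)$ has \emph{rank at most two} if its $Z$-spectrum is concentrated on the degenerate forms.

\begin{proposition}\label{prop:rank2}
The representation $\Sigma_T$ has rank at most two at every finite place.
\end{proposition}

\begin{proof}
We identify groups with their $F_v$-points and denote twisted coinvariants by subscripts. Let $\calV$ be the space of smooth vectors in $L^2_T$. Then $\calV_{U,\psi_{T'}}=0$ for every $T'\in J(F_v)$ of rank three. By Corollary~\ref{cor:model}, $\calV_{U,\psi_T}$ maps onto a dense subspace of $\Sigma_T$. So it suffices to show that $(\calV_{U,\psi_T})_{Z,\xi}=0$ for nondegenerate $\xi$.

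We use twice the following form of the Stone--von Neumann theorem (see \cite{Wem03}). Let $\mathcal N$ be the Heisenberg radical of a parabolic subgroup, $\psi'$ a nontrivial character of its centre $\mathcal Z$, and $\pi$ a smooth representation. Then $\pi_{\mathcal Z,\psi'}$ is the tensor product of the Weil representation and a smooth representation $\pi'$ of a double cover of the derived Levi subgroup. For any Lagrangian subspace $\mathcal X$,
\begin{equation}\label{eq:SvN}
\pi_{\mathcal X\mathcal Z,\psi'}\simeq\pi'
\end{equation}
as modules over every unipotent subgroup of the Levi subgroup that preserves $\mathcal X$.

First take $\mathcal Z=U_{2\epsilon_1}$ and $\psi'=\psi_T$. The derived Levi subgroup is $\Spin(W)$ with $\dim W=12$, and we identify its Lie algebra with $\Lambda^2W$. Let $u,u'\in W$ have the weights $\epsilon_2+\epsilon_3$ and $\epsilon_2-\epsilon_3$, and let $W_0$ be the $8$-dimensional zero weight space. The group $U'=U\cap\Spin(W)=u\wedge u^\perp$ is the lower right $2\times2$ block of $J$, and \eqref{eq:SvN} gives
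\[
\calV_{U,\psi_{a_1e_1+T'}}\simeq\calV'_{U',\psi_{T'}}\qquad(T'\in H_2(C)).
\]
So $\calV'$ has no coinvariants for anisotropic characters of $u\wedge u^\perp$. By conjugation the same holds for $x\wedge x^\perp$, for every isotropic $x\neq0$ in $W$.

The groups $H$ and $\Spin(W)$ share the subgroup $\Spin(C)$. It acts on $W_0$ by a half-spin representation of the summand $a_1a_2n_C$ of $V$. By triality we may therefore choose the isotropic subspace so that $Z=x\wedge(x^\perp\cap W_0)$ with $x\in W_0$ isotropic. The nondegenerate characters of $Z$ are then the anisotropic ones.

Now apply \eqref{eq:SvN} to $\calV'$, with $\mathcal Z=U_{2\epsilon_2}$, which is spanned by $u\wedge u'$, and $\psi'=\psi_T$. Let $W_1\subseteq W_0$ be a maximal isotropic subspace containing $x$. The Lagrangians $\mathcal X=u\wedge W_0$ and $\mathcal X'=\langle u,u'\rangle\wedge W_1$ are both $Z$-stable. Hence $(\calV_{U,\psi_T})_{Z,\xi}$ is a quotient of
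\[
(\calV'_{\mathcal X\mathcal Z,\psi'})_{Z,\xi}\simeq(\calV'_{\mathcal X'\mathcal Z,\psi'})_{Z,\xi}.
\]
This is a quotient of $\calV'_{A,\xi}$, where $A=Z\oplus(x\wedge\langle u,u'\rangle)$ and $\xi$ is trivial on the second summand. Let $y\in x^\perp\cap W_0$ be an anisotropic vector that defines $\xi$. The extensions of $\xi$ from $A$ to $x\wedge x^\perp$ are defined by the vectors in $y+\langle u,u'\rangle$, and all of these are anisotropic. Thus $\calV'_{A,\xi}=0$.
\end{proof}

\subsection{Theta series}

Let $\omega$ be the Weil representation of $\Mp_2(\A)$ on $\calS(V(\A))$ defined by $\psi$ and $\mathsf q$. For $\varphi\in\calS(V(\A))$ and $a\in F^\times$ put
\[
\theta_\varphi(h)=\sum_{y\in V(F)}\varphi(yh),\qquad\theta^a_\varphi(h)=\sum_{y\in V(F),\ \mathsf q(y)=a}\varphi(yh).
\]
By Weil's convergence criterion \cite{Wei65} for $V^2$, these functions lie in $L^2([H])$ and depend continuously on $\varphi$. Let $\Sigma^\theta$ be the closure of the space of all $\theta_\varphi$. It is invariant and not orthogonal to the constants, so it contains them.

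\begin{lemma}\label{lem:quadrics}
The $\theta^a_\varphi$ with $a\in F^\times$ and $\varphi\in C_c^\infty(V(\A))$ span a dense subspace of $\Sigma^\theta$.
\end{lemma}

\begin{proof}
The $\theta^a_\varphi$ are Fourier coefficients of $g\mapsto\theta_{\omega(g)\varphi}$, so they lie in $\Sigma^\theta$. If $f$ is orthogonal to all of them, then the genuine function $g\mapsto\langle\theta_{\omega(g)\varphi},f\rangle$ on $[\Mp_2]$ equals its constant term. It is then left invariant under a dense subgroup of $\Mp_2(\A)$, and so it vanishes.
\end{proof}

\begin{theorem}\label{thm:converse}
A closed invariant subspace of $L^2([H])$ that has rank at most two at every finite place is contained in $\Sigma^\theta$.
\end{theorem}

The proof occupies Sections~\ref{sec:Satake}--\ref{sec:doubling}. Let $\Sigma'$ be the largest invariant subspace of $(\Sigma^\theta)^\perp$ that has rank at most two at every finite place. We assume that $\Sigma'\neq0$ and derive a contradiction.

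\subsection{Satake parameters}\label{sec:Satake}

Let $\tH=\GSpin(V)$. Its spinor norm $\sn$ is $z\mapsto z^2$ on the centre $\Gm$, and we twist representations by characters through $\sn$. Choose a unitary Hecke character $\chi_0$ whose restriction to the centre $\mu_2(\A)$ of $H(\A)$ occurs in $\Sigma'$. Let $\widetilde\Sigma\subseteq L^2([\tH],\chi_0)$ consist of the $f$ such that $h\mapsto f(hg)$ lies in $\Sigma'$ for almost all $g$.

The space $\Sigma'$ is stable under conjugation by $\tH(F)$. Moreover $H(\A)\cap\A^\times\tH(F)=\mu_2(\A)H(F)$, since an element of $F$ that is a square everywhere locally is a square. Hence $\widetilde\Sigma$ is induced from the $\chi_0$-part of $\Sigma'$, regarded as a representation of $\A^\times\tH(F)H(\A)$. So $\widetilde\Sigma$ is nonzero and has rank at most two at every finite place. By strong approximation it has no $H(F_v)$-fixed vectors for finite $v$.

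Choose a finite set $S$ of places that contains $w$, the archimedean and dyadic places, and those whose residue field has order $q=q_v\leq49$. We take $S$ so large that all data are unramified outside $S$ and that $\widetilde\Sigma^{K^S}\neq0$, where $K^S=\prod_{v\notin S}K_v$ is hyperspecial. An unramified representation $\sigma$ of $\tH(F_v)$ has a Satake parameter $c(\sigma)\in\mathrm{GSp}_8(\CC)$, which we identify with its eight eigenvalues. Let $\varpi$ be a uniformizer at $v$.

\begin{lemma}\label{lem:Satake}
Let $v\notin S$, and let $\sigma$ be an irreducible unitary unramified representation of $\tH(F_v)$ that is not one-dimensional.
\begin{enumerate}
\item All eigenvalues of $c(\sigma)$ have absolute value at most $q^{5/2}$, and at most one has absolute value greater than $q^2$.
\item If $\sigma$ has rank at most two, there is a unique unramified unitary character $\chi$ such that $\sigma\otimes\chi^{-1}$ is a quotient of $\calS(V(F_v))$. We have
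\[
c(\sigma)=\chi(\varpi)\cdot\{q^{\pm5/2},q^{\pm3/2},q^{\pm1/2},\alpha^{\pm1}\},\qquad|\alpha^{\pm1}|\leq q^2,
\]
and $\tr c(\sigma)\neq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
After an unramified unitary twist, $\sigma$ is a representation of the split group $\SO_9(F_v)$.

(1) By the classification of the unramified unitary dual \cite{MT11}, the logarithms to base $q$ of the absolute values of the eigenvalues form a union of strings $\{x-\frac{l-1}2,\dots,x+\frac{l-1}2\}$ with $|x|<1$. Each string either has $x=0$ and even length $l$, or is paired with a second string which is its negative. The length $8$ occurs only for one-dimensional representations. So either there is a string with $l=6$ and $x=0$, or all strings have $l\leq4$. In both cases the claim follows.

(2) By Li's classification \cite{Li89b}, an irreducible unitary representation of $\upO(V)(F_v)$ of rank at most two is a character, or the twist by a character of a theta lift from $\Mp_2(F_v)$. So $\sigma\otimes\chi^{-1}$ is a quotient of $\calS(V(F_v))$ for some unitary $\chi$. Then some nonzero Schwartz function transforms under $K_v$ by $\chi^{-1}\circ\sn$. Every vector is fixed by elements of $K_v$ of arbitrary unit spinor norm, so $\chi$ is unramified. The shape of $c(\sigma)$ is given by Kudla's theorem on the cuspidal support of theta lifts \cite{Kud86}, and (1) bounds $\alpha$. Thus $\chi$ is determined by the largest eigenvalue, and $|\tr c(\sigma)|\geq q^{5/2}-7q^2>0$.
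\end{proof}

Decompose $\widetilde\Sigma^{K^S}$ under the commutative spherical Hecke algebra outside $S$. For almost every point $c=(c_v)_{v\notin S}$ of the spectrum, Lemma~\ref{lem:Satake} gives characters $\chi_v(c)$ with $\chi_v(c)^2=\chi_{0,v}$. This leaves two possibilities at each place.

\subsection{Restriction to $\Spin(4)$}

Let $\Xi$ be the finite set of Hecke characters $\chi$ that are unramified outside $S$ and satisfy $\chi^2=\chi_0$.

\begin{proposition}\label{prop:signs}
For almost every $c$ there is $\chi\in\Xi$ with $\chi_v(c)=\chi_v$ for all $v\notin S$.
\end{proposition}

We restrict to a small subgroup, in the manner of Burger and Sarnak \cite{BS91}, and use the following theorem.

\begin{fact}[{\cite[Theorem 4.1.2]{Ram00}}]\label{fact:Ram}
Two unitary cuspidal representations of $\GL_2(\A)$ that are twists of each other at almost all places are twists of each other by a Hecke character.
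\end{fact}

\begin{proof}[Proof of Proposition~\ref{prop:signs}]
The algebra $C$ contains a quaternion division algebra $D$, which we include in the data that are unramified outside $S$. It gives a subspace $V_4\subseteq V$ and a subgroup
\[
\tH_4=\GSpin(V_4)=\{(a,b)\in D^\times\times D^\times:n_D(a)=n_D(b)\}\subseteq\tH ,
\]
acting on $V_4\simeq D$ by $x\mapsto a^{-1}xb$. Let $v\notin S$ and $K'_v=K_v\cap\tH_4$. We write Satake transforms for $\tH_4(F_v)$ in terms of the parameters $\{\alpha_1,\alpha_2\}$ and $\{\beta_1,\beta_2\}$ of the two factors $\GL_2(F_v)$. For an unramified character $\chi$ of $F_v^\times$, let $A_{v,\chi}$ and $B_v$ be the Hecke operators with Satake transforms
\[
\prod_{i,j}(\alpha_i\beta_j-\chi(\varpi))\qquad\text{and}\qquad(\alpha_1+\alpha_2)(\beta_1+\beta_2).
\]
Let $\sigma$ and $\chi$ be as in Lemma~\ref{lem:Satake}(2), and let $e\in\sigma$ be a spherical unit vector. We claim that
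\begin{equation}\label{eq:AB}
A_{v,\chi}e=0,\qquad\langle B_ve,e\rangle\neq0 .
\end{equation}
For the first identity it suffices to show that $A_{v,1}$ annihilates the $K'_v$-invariant Schwartz functions on $V_4(F_v)=M_2(F_v)$. On each nonzero level set of the determinant, such a function agrees with a bi-$\GL_2(\mathcal O_v)$-invariant function on $\GL_2(F_v)$. On bi-invariant functions, left and right convolution by the spherical Hecke algebra coincide. So a Hecke operator acts through the restriction of its Satake transform to $\beta_i=\alpha_i^{-1}$, which is zero for $A_{v,1}$. For the second claim, $B_v$ is a multiple of the characteristic function of $K'_vmK'_v$ with $m=(\diag(\varpi,1),\diag(\varpi,1))$. The element $m$ represents the minuscule cocharacter of $\tH$ belonging to the standard representation of $\mathrm{GSp}_8$. Hence $\langle B_ve,e\rangle$ is a nonzero multiple of $\langle\sigma(m)e,e\rangle$, and so of $\tr c(\sigma)$.

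Let $S'$ be a finite set of places outside $S$, and let $(\chi'_v)_{v\in S'}$ be a value that $(\chi_v(c))_{v\in S'}$ takes on a set of positive measure. Since $\Xi$ is finite, it is enough to find $\chi\in\Xi$ with these local components. Let $f\neq0$ be a smooth vector in the corresponding spectral subspace. By \eqref{eq:AB}, the function $f'=\prod_{v\in S'}B_vf$ is nonzero. The set $\tH(F)\tH_4(\A)\tH(F_S)$ is dense in $\tH(\A)$ by strong approximation. After translating $f$ by an element of $\tH(F_S)$, we may thus assume that $f'|_{\tH_4(\A)}\neq0$.

Since $[\tH_4]$ is compact modulo $\A^\times$, this restriction has a nonzero projection to an irreducible automorphic representation $\pi$, unramified outside $S$. By \cite[Theorem 4.14]{HiS12}, $\pi$ occurs in the restriction of an automorphic representation $\tau_1\boxtimes\tau_2$ of $D^\times\times D^\times$. The central characters of $\tau_1$ and $\tau_2$ have product $\chi_0$. For $v\notin S$ the pair $(\tau_{1,v},\tau_{2,v})$ is unramified up to a twist of the form $(\xi,\xi^{-1})$.

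For $v\in S'$ the operator $A_{v,\chi'_v}$ annihilates $f'$. For $v\notin S\cup S'$ the product of the operators $A_{v,\chi}$ over the two unramified square roots $\chi$ of $\chi_{0,v}$ annihilates $f'$. It follows that
\[
\tau_{2,v}\simeq\tau_{1,v}^\vee\otimes\chi'_v\qquad(v\notin S),
\]
with suitable unramified $\chi'_v$ for $v\notin S\cup S'$. Hence $\tau_2\simeq\tau_1^\vee\otimes\chi$ for a Hecke character $\chi$. This is clear if $\tau_1$ is one-dimensional, and otherwise follows from Fact~\ref{fact:Ram} and the Jacquet--Langlands correspondence. Comparing central characters gives $\chi^2=\chi_0$.

For $v\notin S$, twisting by $\chi_v/\chi'_v$ preserves $\tau_{1,v}$. So this character is unramified, and it is trivial unless $\alpha_1+\alpha_2=0$. For $v\in S'$ the operator $B_v$ is nonzero on $\pi_v$, by the construction of $f'$, so $\alpha_1+\alpha_2\neq0$. Thus $\chi\in\Xi$ and $\chi_v=\chi'_v$ for $v\in S'$.
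\end{proof}

Choose $\chi\in\Xi$ that occurs with positive measure, and twist the corresponding spectral subspace by $\chi^{-1}$. We obtain a nonzero closed subspace
\[
\calE\subseteq L^2([\SO(V)])^{K^S}
\]
that is invariant under $\SO(V)(F_S)$ and the Hecke algebra. It is orthogonal to all characters and to all theta series $\theta_\varphi$ on $[\SO(V)]$, because on each orbit $[H]g$ its elements belong to $\Sigma'$. Its Satake parameters are
\begin{equation}\label{eq:parameters}
c_v=\{q^{\pm5/2},q^{\pm3/2},q^{\pm1/2},\alpha_v^{\pm1}\},\qquad|\alpha_v^{\pm1}|\leq q^2 .
\end{equation}

\subsection{The doubling method}\label{sec:doubling}

Let $V^\square=V\oplus(-V)$, and let $P^\square\subseteq\SO(V^\square)$ be the stabilizer of the diagonal. Let $E(\cdot,\Phi_s)$ be the Eisenstein series of a $K$-finite standard section $\Phi_s$ of the normalized induced representation $\Ind_{P^\square}^{\SO(V^\square)}|\det|^s$. It converges for $\operatorname{Re}s>4$. We write $\Phi^\circ_{s,v}$ for the spherical section.

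\begin{fact}\label{fact:doubling}
\begin{enumerate}
\item \textup{\cite{PSR87}} For $\operatorname{Re}s>4$ the function $h\mapsto\Phi_s(h,1)$ is integrable on $\SO(V)(\A)$. For $v\notin S$ the function $\Phi^\circ_{s,v}(\cdot,1)$ acts on a spherical vector with parameter $c_v$ by the scalar
\[
\det(1-c_vq^{-s-1/2})^{-1}\prod_{j=1}^4\zeta_v(2s+2j)^{-1}.
\]
\item \textup{\cite{KR90,Moe97}} The series $E(h,\Phi_s)$ has at most a simple pole at $s=3$. There is $\varphi\in\calS(V^\square(\A))$ such that
\[
\operatorname*{Res}_{s=3}E(h,\Phi_s)=\int_{[\SL_2]}\ \sum_{x\in V^\square(F)}(\omega^\square(g)\varphi)(xh)\,dg ,
\]
where $\omega^\square$ is the Weil representation and the integrand is rapidly decreasing, locally uniformly in $h$.
\end{enumerate}
\end{fact}

Part (2) is the regularized Siegel--Weil formula, with the regularizing operator absorbed into $\varphi$; see also \cite{GQT14}. On the full orthogonal group one also needs twists by sign characters, which are trivial on $\SO(V^\square)$.

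\begin{proof}[Proof of Theorem~\ref{thm:converse}]
The group $\SO(V)\times1$ acts simply transitively on an open subset of $P^\square\backslash\SO(V^\square)$. We take $\Phi_{s,v}$ spherical for $v\notin S$, and supported in this open set for finite $v\in S$. At an archimedean place we take
\[
\Phi_{s,v}(h,1)=p_v(h)\,\Phi^\circ_{s+2,v}(h,1),
\]
where $p_v$ is a $K$-finite function on the flag variety. This is a $K$-finite standard section, because $\Phi^\circ_{s+2,v}(h,1)/\Phi^\circ_{s,v}(h,1)$ is a power of the squared modulus of a normalized Pl\"ucker coordinate. The function $a_s=\prod_{v\in S}\Phi_{s,v}(\cdot,1)$ is holomorphic for $\operatorname{Re}s>2$ with values in $L^1(\SO(V)(F_S))$, and the possible $a_3$ span a dense subspace of this space.

Let $L^2_\circ\subseteq L^2([\SO(V)])^{K^S}$ be the orthogonal complement of the finitely many characters. Choose a continuous compactly supported $f\in L^2_\circ$ whose projection $P_\calE f$ to $\calE$ is nonzero, and put
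\[
u_s(h)=\int_{[\SO(V)]}E((h_1,h),\Phi_s)f(h_1)\,dh_1 .
\]
By the support condition at $w$, only the open orbit contributes to the Eisenstein series. Thus $E((h_1,h),\Phi_s)=\sum_{\gamma\in\SO(V)(F)}\Phi_s(h^{-1}\gamma h_1,1)$ for $\operatorname{Re}s>4$, and
\begin{equation}\label{eq:us}
u_s=R(a_s)\Lambda_sf .
\end{equation}
Here $\Lambda_s$ is the operator on $L^2_\circ$ that multiplies by the product over $v\notin S$ of the scalars in Fact~\ref{fact:doubling}(1).

By strong approximation, Lemma~\ref{lem:Satake}(1) applies almost everywhere on the spectrum of $L^2_\circ$. So $\Lambda_s$ is holomorphic for $\operatorname{Re}s>3$, the identity \eqref{eq:us} persists there, and
\[
\|\Lambda_s\|\leq\zeta^S(s-2)\,\zeta^S(s-\tfrac32)^7\qquad(s>3).
\]
Hence $(s-3)u_s$ stays bounded in $L^2$ as $s$ decreases to $3$. It converges locally uniformly to the residue $u$ of $u_s$, and so it converges to $u$ weakly in $L^2$.

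By \eqref{eq:parameters}, the restriction of $\Lambda_s$ to $\calE$ is $\zeta^S(s-2)$ times an Euler product that converges absolutely near $s=3$, uniformly in $c$. Thus $(s-3)\Lambda_s|_\calE$ converges in norm to an invertible operator $\Lambda$, and $P_\calE u=R(a_3)\Lambda P_\calE f$. For a suitable section this is nonzero.

On the other hand, $u$ is a theta series. With $\varphi$ as in Fact~\ref{fact:doubling}(2), put
\[
\varphi^g(y)=\int_{[\SO(V)]}\ \sum_{0\neq y_1\in V(F)}(\omega^\square(g)\varphi)(y_1h_1,y)f(h_1)\,dh_1\qquad(y\in V(\A)).
\]
The omitted term $y_1=0$ contributes nothing because $\int f=0$. So $u=\int_{\mathfrak F}\theta_{\varphi^g}\,dg$, where $\mathfrak F$ is a fundamental domain for $[\SL_2]$ inside a Siegel set. Since $h_1$ stays in a compact set and $y_1\neq0$, every Schwartz seminorm of $\varphi^g$ is rapidly decreasing on $\mathfrak F$. Hence $\varphi'=\int_{\mathfrak F}\varphi^g\,dg$ is a Schwartz function, and $u=\theta_{\varphi'}$. This forces $P_\calE u=0$, a contradiction.
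\end{proof}

\subsection{Decomposition of the space of theta series}

For a genuine unitary representation $\tau$ of $\Mp_2(\A)$, consider on $\calS(V(\A))\otimes\bar\tau$ the Hermitian form
\begin{equation}\label{eq:form}
\langle\varphi_1\otimes\bar\xi_1,\varphi_2\otimes\bar\xi_2\rangle=\int_{\SL_2(\A)}\langle\omega(g)\varphi_1,\varphi_2\rangle\overline{\langle\tau(g)\xi_1,\xi_2\rangle}\,dg
\end{equation}
of \cite{Ral84,Li89a}. The first factor is integrable, since at each place it decays like $|t|^{-9/2}$ on the diagonal torus. If the form is semidefinite, we denote the Hausdorff completion by $\theta_T(\tau)$. The same definition is used locally.

For irreducible $\tau$ the form is the product of the local forms, so $\theta_T(\tau)=\bigotimes_v\theta_T(\tau_v)$. By Howe duality \cite{How89,GT16}, $\theta_T(\tau_v)$ is zero, or it is an irreducible representation of $\upO(V)(F_v)$ that determines $\tau_v$. It is nonzero wherever $C$ splits, because the dual pair is then in the stable range \cite{Li89a}. If $V$ is definite at $v$, it is nonzero exactly when $\tau_v$ is the discrete series of weight $k+\frac92$ occurring in $\omega_v$ for some $k\geq0$, and then it is $\calH^k(\RR^9)$.

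To pass from $\upO(V)$ to $H$ we need a lemma. Let $\sgn$ be the character of $\upO(1,8)$ that is trivial on $\upO(8)$ and has $\sgn(-1)=-1$.

\begin{lemma}\label{lem:distributions}
Let $\chi$ be a character of $\upO(V)(F_v)$ that is trivial on the image of $H(F_v)$. If $V(F_v)^2$ carries a nonzero $\chi$-equivariant tempered distribution, then $\chi=1$, or $V$ has signature $(1,8)$ at $v$ and $\chi=\sgn$.
\end{lemma}

\begin{proof}
At a finite place, any two vectors are fixed by the orthogonal group of a nondegenerate $5$-dimensional subspace, and a nontrivial $\chi$ remains nontrivial on this group. The claim then follows from the localization principle of Bernstein and Zelevinsky. At an archimedean place, every $\chi$ other than those listed is nontrivial on the stabilizer of any two vectors in the maximal compact subgroup. Averaging against $\chi$ over the maximal compact subgroup therefore annihilates all Schwartz functions.
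\end{proof}

\begin{proposition}\label{prop:theta}
We have $\Sigma^\theta\simeq\CC\oplus\int^\oplus\theta_T(\tau)\,d\mu(\tau)$, and each $\theta_T(\tau)$ is zero or irreducible under $H(\A)$. The discrete part of the integral comes from the discrete spectrum of $\Mp_2$. It is multiplicity free if $V$ has signature $(1,8)$ at no more than one place.
\end{proposition}

\begin{proof}
Consider a theta series of $V^2$. Its average over $[H]g$ is a function of $g$ on the compact abelian group $\upO(V)(F)H(\A)\backslash\upO(V)(\A)$. A nontrivial character of this group is nontrivial at some finite place, so the function is constant by Lemma~\ref{lem:distributions}. We may therefore compute $\langle\theta_{\varphi_1},\theta_{\varphi_2}\rangle$ by the convergent Siegel--Weil formula for $\Mp_4\times\upO(V)$ \cite{Wei65}. As in \cite{Ral84}, the two orbits of $\SL_2(F)\times\SL_2(F)$ on Lagrangian planes give
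\[
\langle\theta_{\varphi_1},\theta_{\varphi_2}\rangle=\int_{[H]}\theta_{\varphi_1}\cdot\int_{[H]}\overline{\theta_{\varphi_2}}+\sum_{\gamma\in\SL_2(F)}\langle\omega(\gamma)\varphi_1,\varphi_2\rangle .
\]
Let $\theta^\circ_\varphi$ be $\theta_\varphi$ minus its mean. For genuine $\xi\in C_c([\Mp_2])$, map $\varphi\otimes\bar\xi$ to $\int_{[\SL_2]}\theta^\circ_{\omega(g)\varphi}\overline{\xi(g)}\,dg$. The image of this map is dense in $\Sigma^\theta\ominus\CC$. By unfolding, the map is isometric for the form \eqref{eq:form} attached to $\int^\oplus\tau\,d\mu(\tau)$. That form is bounded in $\xi_1,\xi_2$ and is the integral of the forms attached to the $\tau$. Since the $\xi_i$ may be multiplied by any bounded function of $\tau$, the latter forms are semidefinite almost everywhere, and the completion is the asserted direct integral.

Let $\sigma=\theta_T(\tau_v)$ and $\sigma'=\theta_T(\tau'_v)$ be nonzero. Then
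\[
\Hom_{H(F_v)}(\sigma,\sigma')=\bigoplus_\chi\Hom_{\upO(V)(F_v)}(\sigma\otimes\chi,\sigma'),
\]
and a nonzero summand gives a $\chi$-equivariant distribution on $V(F_v)^2$. So only $\chi=1$ contributes, unless the signature is $(1,8)$ and $-1$ acts on $\sigma$ and $\sigma'$ by different signs. Taking $\sigma=\sigma'$ proves irreducibility. We also see that a nonzero $\theta_T(\tau)|_{H(\A)}$ determines $\tau$ up to finitely many choices. Hence the continuous spectrum of $\Mp_2$ contributes no irreducible subrepresentation.

The element $-1\in\upO(V)(F)$ acts trivially on theta series, so the local signs have product one. If there is at most one place of signature $(1,8)$, then $\theta_T(\tau)|_{H(\A)}$ therefore determines $\tau$. The last assertion now follows from Waldspurger's multiplicity one theorem for $\Mp_2$ \cite{Wal91}.
\end{proof}

\section{The singular spectrum of $E_7$}\label{sec:spectrum}

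It remains to show that all theta series of $V_T$ occur in $\Sigma_T$. We then derive the theorems of the introduction.

\subsection{Restrictions of theta functions}

Let $\delta_0$ be the modulus character of a minimal $F$-parabolic subgroup of $G$. Let $A_0^+$ be the closed positive chamber in the real split component of its Levi factor.

\begin{proposition}\label{prop:rank1}
For each $T\in\calT_1$ the space $L^2_T$ is an irreducible representation $\Pi_T$ extending $\Ind_T(1)$. Every theta function $\vartheta$ satisfies
\[
|\vartheta(ak)|\ll_\varepsilon\delta_0(a)^{2/9+\varepsilon}
\]
for $a\in A_0^+$ and $k$ in a compact subset of $G(\A)$.
\end{proposition}

\begin{proof}
Consider first the representation of Fact~\ref{fact:min}. The real parts of the exponents of its constant terms are restrictions of exponents of its component at $w$. So \eqref{eq:exponents} and \cite[Lemma I.4.1]{MW95} give the bound for its $K$-finite vectors. The bound passes to smooth vectors, since by the Casselman--Wallach theorem these are convolutions of $K$-finite vectors with rapidly decreasing functions. In particular the representation lies in $L^2_1$.

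By Corollary~\ref{cor:model}, each $L^2_T$ is zero or irreducible, and the nonzero ones are inequivalent. So the representation just considered is one of them. The centre of the Levi subgroup of the adjoint group acts on $U$ by arbitrary scalars, and its rational points permute the $L^2_T$ transitively. Hence all $L^2_T$ are nonzero and have the same exponents.
\end{proof}

Let $E$ be a quadratic \'etale algebra with involution $x\mapsto\bar x$. On $G_E$ we take Fourier coefficients with respect to $\psi\circ\tr_{E/F}$. For $x\in J\otimes E$ of rank one (in each component, if $E$ is split), let $\Pi^E_x$ be the representation of Proposition~\ref{prop:rank1} that belongs to the orbit of $x$.

\begin{theorem}\label{thm:span}
The restriction to $G(\A)$ of a theta function on $G_E$ is a smooth vector in $L^2_\sing$. For $T\in\calT_2$ we have $\Sigma_T=\Sigma^\theta$, and $L^2_T$ lies in the closed span of the restrictions of smooth vectors in the $\Pi^E_x$ with $x+\bar x=T$.
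\end{theorem}

\begin{proof}
Choose a minimal parabolic subgroup of $G_E$ inside that of $G$. Its modulus character restricts to $\delta_0^2$ on $A_0^+$. By Proposition~\ref{prop:rank1}, the restriction $\phi$ of a theta function $\vartheta$ is $O(\delta_0^{4/9+\varepsilon})$ on a Siegel set, and so are its derivatives. Since $4/9<1/2$, it is a smooth vector in $L^2([G])$. Its Fourier coefficients are
\[
\phi_{T'}=\sum_{x+\bar x=T'}\vartheta_x ,
\]
where $x$ has rank at most one. So $\phi$ is singular.

Let $T=a_1e_1+a_2e_2$. The elements of rank at most one are those whose adjoint $x^\#$ vanishes. If $x^\#=(T-x)^\#=0$, then $T\times x=T^\#=a_1a_2e_3$, where $\times$ is the polarization of $\#$. Comparing entries shows that the third row of $x$ is zero. Given $a\in F^\times$, let $E=F[\delta]$ with $\delta^2=1/(4a)$. The solutions of $x+\bar x=T$ of rank at most one are then
\[
x_y=\tfrac12T+\delta y,\qquad y\in V_T(F),\quad\mathsf q(y)=a .
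\]

Fix one such $y$, and let $H_y=\Spin(y^\perp)$ be its stabilizer in $H_T$. Choose a smooth $\vartheta\in\Pi^E_{x_y}$ with $\vartheta_{x_y}(1)\neq0$. By Proposition~\ref{prop:invariance} over $E$, the formula $\mathcal W(yh)=\vartheta_{x_y}(h)$ defines a smooth function on $yH_T(\A)$. This orbit is open in the adelic quadric $\{\mathsf q=a\}$. By the Hasse principle for $H_y$, its rational points form a single $H_T(F)$-orbit.

Let $\eta\in\calS(U(\A_E))$ be such that $\hat\eta$ is supported in a small neighbourhood of $x_y$, and let $\phi$ be the restriction of $R(\eta)\vartheta$. Then
\[
\phi_T(h)=\sum_{\gamma\in H_y(F)\backslash H_T(F)}\hat\eta(x_y\gamma h)\,\mathcal W(y\gamma h)\qquad(h\in H_T(\A)).
\]
Since $\mathcal W(y)\neq0$, we obtain in this way $\theta^a_\varphi$ for every $\varphi$ supported near $y$. Orbits of $H_T(\A)$ without rational points do not contribute to $\theta^a_\varphi$. By translation and a partition of unity we therefore obtain $\theta^a_\varphi$ for all $\varphi\in C_c^\infty(V_T(\A))$.

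Let $\calV$ be the closed span in the statement. It is $G(\A)$-invariant, so it is stable under the projection to $L^2_T$, which is a spectral projection of $U(\A)$. By Corollary~\ref{cor:model} and Lemma~\ref{lem:quadrics}, the subspace of $\Sigma_T$ that corresponds to $\calV\cap L^2_T$ contains $\Sigma^\theta$. But $\Sigma_T\subseteq\Sigma^\theta$ by Proposition~\ref{prop:rank2} and Theorem~\ref{thm:converse}. Hence the three spaces are equal.
\end{proof}

This proves Theorem~\ref{thm:A}, since $L^2_{\leq1}$ is generated by the restrictions of the functions $\vartheta\otimes1$ for $E=F\times F$.

\subsection{The spectral decomposition}\label{sec:decomposition}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
We have $L^2_\sing=\CC\oplus L^2_1\oplus L^2_2$, and Proposition~\ref{prop:rank1} describes $L^2_1$. For $T\in\calT_2$, Theorem~\ref{thm:span} and Proposition~\ref{prop:theta} give
\[
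L^2_T|_{Q(\A)}\simeq\Ind_T(1)\oplus\int^\oplus\Ind_T(\theta_T(\tau))\,d\mu(\tau).
\]
The diagonal operators of this decomposition commute with $G(\A)$ by Corollary~\ref{cor:model}, so it is a decomposition into representations of $G(\A)$. The extensions are unique by Lemma~\ref{lem:local}. By Mackey's theorem, $\Ind_T$ preserves irreducibility and inequivalence, and different $T$ give disjoint representations. The remaining assertions thus follow from Proposition~\ref{prop:theta} and the discussion before it.
\end{proof}

\subsection{The next-to-minimal representation of $E_{7(-25)}$}\label{sec:ntm}

From now on $F=\QQ$ and $C$ is definite.

\begin{proof}[Proof of Theorem~\ref{thm:C}]
The half sum of the positive restricted roots of $G(\RR)$ is $(17,9,1)$. The representation $\pi_\ntm$ is the spherical constituent of the Heisenberg principal series with parameter $\pm7$ \cite{FWZ23}, so its spherical parameter is $(7,9,1)$. Let $T=e_1-e_2$. Sahi \cite{Sah92,Sah93} showed that the spherical constituent of the unnormalized induced representation $\Ind_Q^G|\lambda|^8$ is unitary and restricts to $Q(\RR)$ as $\Ind_T(1)$. Its parameter $(8,8,8)-(17,9,1)$ is Weyl conjugate to $(7,9,1)$. So it is $\pi_\ntm$.

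By Lemma~\ref{lem:global}, the $\pi_\ntm$-isotypic subspace of $L^2([G])$ lies in $L^2_T$. By Lemma~\ref{lem:local} and Mackey's theorem, it corresponds to the space of $H_T(\RR)$-fixed vectors in $\Sigma_T$. Since $H_T(\RR)=\Spin(1,8)$ is noncompact, strong approximation shows that these are the constants.
\end{proof}

\subsection{Singular modular forms}\label{sec:holomorphic}

Let $f$ be a holomorphic modular form on the exceptional tube domain for a congruence subgroup $\Gamma$, whose weight is an irreducible algebraic representation $\varrho$ of $L$. It is called singular if its Fourier expansion involves only elements of rank at most two. Let $\phi$ be the associated vector-valued automorphic form on $[G]$. For Siegel modular forms the next statement is due to Weissauer \cite{Wes83}.

\begin{lemma}\label{lem:holomorphic}
If $f$ is singular, then the components of $\phi$ lie in $L^2_\sing$.
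\end{lemma}

\begin{proof}
Let $\calV$ be the space generated by the components of $\phi$ under $G(\RR)$ and its Lie algebra. Regard the cubic norm as an element $\Delta$ of the enveloping algebra of $U(\RR)$. By assumption $(R(\Delta)\phi')(1)=0$ for all $\phi'\in\calV$. Left invariance under $\Gamma$ gives the same identity for $\Ad(\gamma)\Delta$, $\gamma\in\Gamma$. By the Borel density theorem it holds for $\Ad(g)\Delta$, $g\in G(\RR)$. Hence $R(\Delta)\phi'$ vanishes on $G(\RR)$, and by strong approximation on $G(\A)$. So $\phi$ has rank $r\leq2$, and we may assume that $r\geq1$.

For $l\in L(\RR)$ and $g_\fin\in G(\A_\fin)$ we have
\[
\phi_T(lg_\fin)=e^{-2\pi\tr(Tl)}\varrho(l)^{-1}c_T(g_\fin),
\]
and the vector $c_T(g_\fin)$ is fixed by an arithmetic subgroup of the stabilizer of $T$. Let $m\in\{0,1,2\}$, and let $T$ be supported in the upper left $m\times m$ block. The groups $U_{\epsilon_j-\epsilon_i}$ with $j>m$ and $i\neq j$ fix $T$, so by Zariski density they fix $c_T(g_\fin)$. Since $\varrho$ is irreducible, $h_3$ acts by a single character on the vectors fixed by $U_{\epsilon_3-\epsilon_1}U_{\epsilon_3-\epsilon_2}$. Proposition~\ref{prop:invariance}, applied to a nonzero coefficient of rank $r$, shows that $\varrho(h_3(t))^{-1}$ acts on them by $t^{4r}$. For $m<j<3$ the element $h_j(t)h_3(t)^{-1}$ lies in the group generated by $U_{\pm(\epsilon_3-\epsilon_j)}$, so it fixes $c_T(g_\fin)$. Thus $\phi_T$ transforms under $b_m(t)=h_{m+1}(t)\cdots h_3(t)$ by $t^{4r(3-m)}$.

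The cocharacters $b_0,b_1,b_2$ define the three maximal $\QQ$-parabolic subgroups of $G$, and the constant term along the $m$-th of them is the sum of these $\phi_T$. Its exponent is at most $24$, $16$, $8$ respectively. The square roots of the modulus characters have the exponents $27$, $26$, $17$. By Langlands' criterion \cite[Lemma I.4.11]{MW95}, $\phi$ is square integrable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
The Fourier coefficients of a holomorphic form are indexed by positive semidefinite elements. So the components of $\phi$ lie in $\CC\oplus L^2_{e_1}\oplus L^2_T$ with $T=e_1+e_2$. We have
\[
\pi_{\min}|_{Q(\RR)}\simeq\Ind_{e_1}(1),\qquad\pi_k|_{Q(\RR)}\simeq\Ind_T(\calH^k(\RR^9))
\]
by \cite{VR76} and \cite{DS98}. By Lemma~\ref{lem:local}, the real component of $\Pi_{e_1}$ is $\pi_{\min}$, and $\Pi_T=\pi_0\otimes\Pi_\fin$. Since $V_T$ is definite, $\Pi_T(\tau)$ is nonzero exactly when $\tau_\infty$ is the holomorphic discrete series of some weight $k+\frac92$. Such $\tau$ are cuspidal, and the real component of $\Pi_T(\tau)$ is $\pi_k$. Theorem~\ref{thm:B} now gives the possible weights and the module structure.

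If $x+\bar x=T$ as in Theorem~\ref{thm:span}, then $a=\mathsf q(y)>0$. So $E$ is $\QQ\times\QQ$ or real quadratic, and $x$ is positive semidefinite at both real places. The archimedean component of $\Pi^E_x$ is then $\pi_{\min}\otimes\pi_{\min}$, whose Harish-Chandra module is the algebraic direct sum of those of the $\pi_j$. The restriction map to $L^2([G])$ is continuous on smooth vectors by the closed graph theorem. Hence a singular form of weight $\varrho_k$ that is orthogonal to all brackets $[\vartheta]_k$ is orthogonal to all restrictions from these $\Pi^E_x$, and it vanishes by Theorem~\ref{thm:span}. The span of the brackets is stable under $G(\A_\fin)$, and the modular forms of a given weight and level form a finite-dimensional space. So the brackets span all singular forms of weight $\varrho_k$.
\end{proof}

\begin{remark}
By Proposition~\ref{prop:invariance}, a coefficient of top rank of a singular form factors through the constant term along the Heisenberg parabolic subgroup defined by $h_3$. So there are no nonzero singular cusp forms, and the discrete spectrum in Theorem~\ref{thm:B} is residual.
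\end{remark}

\begin{remark}
Singular automorphic forms that are neither square integrable nor holomorphic are not treated here. At a place where $V_T$ has signature $(1,8)$, we have expressed the nonvanishing of the local lift through the integral \eqref{eq:form}, without listing the $\tau_v$ for which it holds.
\end{remark}

\end{document}
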